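\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rd}{\mathbb R^d}
\newcommand{\pr}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\dW}{\mathsf W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Random walks at bounded distance from Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which random walks in $\rd$ with zero mean and identity covariance can be coupled with a Brownian motion so that, after a change of time, the two paths stay at bounded distance forever. This is possible if and only if the increment is bounded and every homogeneous harmonic cubic polynomial of it has mean zero. Thus the logarithmic error of the Koml\'os--Major--Tusn\'ady approximation disappears for all bounded symmetric walks, whereas the Kreweras walk admits no bounded coupling. As an application we compare exit times of the two processes from arbitrary open sets, and in particular from cones.
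\end{abstract}
\maketitle

\section{Introduction, main results and discussion}
Let $X,X(1),X(2),\ldots$ be independent, identically distributed vectors in $\rd$ with zero mean and identity covariance matrix. Put $S(0)=0$ and
$$
S(n)=X(1)+\cdots+X(n),
$$
and let $B$ be a standard Brownian motion in $\rd$.

Duraj and Wachtel \cite{DuW} obtained invariance principles for $S$ conditioned to stay in a cone. Their main tool, as in Denisov and Wachtel \cite{DW15}, is a coupling of $S$ with $B$. If the two paths are within distance $r$, then the exit of the walk from a set is squeezed between the exits of $B$ from the same set shrunk and enlarged by $r$. But $r$ grows with the time horizon, so a growing layer along the boundary needs separate arguments. For $d=1$ and bounded $X$ this loss can be avoided: Skorokhod's embedding \cite{Sk} keeps the two paths at bounded distance forever, at the price of a change of time. Our aim is to decide when the same is possible in higher dimensions.

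A \emph{matching at distance $r$} between $S$ and a continuous path $Y$ is a sequence $0=\sigma_0\le\sigma_1\le\cdots$, tending to infinity, such that
\begin{equation}\label{match}
|Y(t)-S(n)|\le r\quad\text{for all }n\text{ and all }t\in[\sigma_n,\sigma_{n+1}].
\end{equation}
The answer involves two conditions.
\begin{itemize}
\item {\it Boundedness assumption:} $|X|\le L$ almost surely, for some constant $L$.
\item {\it Cubic assumption:} $\E h(X)=0$ for every homogeneous harmonic polynomial $h$ of degree three.
\end{itemize}
These polynomials are spanned by $(e\cdot x+if\cdot x)^3$ with $e,f$ orthonormal. So the cubic assumption is void for $d=1$, reads $\E X^3=0$ in the complex plane, and holds for every symmetric walk.

\begin{theorem}\label{t.yes}
Under the boundedness and cubic assumptions there are a constant $r$ and a coupling in which $S$ and $B$ almost surely have a matching at distance $r$.
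\end{theorem}

Without a change of time the best error up to time $n$ has order $\log n$. The upper bound is due to Koml\'os, Major and Tusn\'ady \cite{KMT} for $d=1$, and to Einmahl \cite{Ein} and Zaitsev \cite{Z} in higher dimensions. The lower bound follows from the Erd\H os--R\'enyi law \cite{ER}. Couplings of this type remain the standard tool even when only the shape of the path matters; see \cite{H,Q} for recent versions. An exact embedding is in general impossible for $d\ge2$, since $B$ does not hit points. Lyons and Sullivan \cite{LS} extract certain special walks from Brownian motion, but there the increment cannot be prescribed. We know of no published bound $o(\log n)$ for the distance in \eqref{match}, even for the simple random walk on $\mathbb Z^2$.

\vspace{12pt}

Theorem \ref{t.yes} gives a comparison of exit times in which the geometry of the set plays no role. For an open set $D$ let $\tau_x(D)$ and $\tau^{bm}_x(D)$ be the exit times of $x+S$ and $x+B$. Put $D^-=\{z:{\rm dist}(z,D^c)>r\}$ and $D^+=\{z:{\rm dist}(z,D)<2r\}$.

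\begin{corollary}\label{c.exit}
Under the assumptions of Theorem \ref{t.yes}, for every $\eps\in(0,1)$ there are $C,c>0$ such that, for all open sets $D$, all $x\in D$ and all $n$,
\begin{align*}
\pr(\tau_x(D)>n)&\ge\pr(\tau_x^{bm}(D^-)>(1+\eps)n)-Ce^{-cn},\\
\pr(\tau_x(D)>n)&\le\pr(\tau_x^{bm}(D^+)>(1-\eps)n)+Ce^{-cn}.
\end{align*}
\end{corollary}

For example, let $K$ be a cone whose spherical section is connected and regular for the Dirichlet problem. Then $\pr(\tau^{bm}_x(K)>t)\sim\varkappa u(x)t^{-p/2}$, where $u$ is positive, harmonic and homogeneous of degree $p$ in $K$ and vanishes outside \cite{BS}. If $K$ is starlike in the sense of \cite{DW15}, there is an $x_0$ with $x_0+K\subset K^-$ and $x_0+K^+\subset K$. Hence all limit points of $n^{p/2}\pr(\tau_x(K)>n)$ lie between $\varkappa u(x-x_0)$ and $\varkappa u(x+x_0)$. Under the further assumptions of \cite{DW15} the limit is $\varkappa V(x)$, where $V$ is the harmonic function of the killed walk. So
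$$
u(x-x_0)\le V(x)\le u(x+x_0).
$$

\vspace{12pt}

Skewness is no obstacle to Skorokhod's embedding, and it does not change the order of the error in \cite{KMT,Z}. Nevertheless the cubic assumption is necessary.

\begin{theorem}\label{t.no}
If the boundedness assumption or the cubic assumption fails, then in every coupling, with probability one, $S$ and $B$ have no matching at any finite distance.
\end{theorem}

The simplest example is the planar walk with steps $\sqrt2\,e^{2\pi ij/3}$, $j=0,1,2$, which is a linear image of the Kreweras walk.

\begin{remark}
For Theorem \ref{t.yes} we replace the walk by a Brownian motion with rare defects, and then push the defects to larger and larger scales. Keeping a coarse skeleton and refilling it with bridges goes back to \cite{KMT}. Here the skeleton forgets time, and the refilling is controlled by Borell's inequality \cite{Bor} and Strassen's theorem \cite{Str}. The cost at each scale is then deterministic and summable.

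For Theorem \ref{t.no} we view both paths from a minimum in a direction $v$, where they become processes conditioned to stay in a half-plane. A corrected diffusion approximation, in the spirit of Siegmund \cite{Sie}, shows that the largest possible mean gap between the two minima is too convex in $v$ to be bounded. The argument gives no rate, and the growth of the optimal distance in Theorem \ref{t.no} remains open.
\hfill$\diamond$
\end{remark}

\section{Construction of the coupling: proof of Theorem \ref{t.yes}}
Let $\cH$ be the space of harmonic polynomials of degree at most three. Our assumptions give $\E h(x+X)=h(x)$ for $h\in\cH$. A polynomial $Q(t,x)$ is \emph{caloric} if $\partial_tQ+\frac12\Delta Q=0$, and $t$ is given degree two. The caloric polynomials of degree at most three are spanned by $\cH$ and
$$
Q_0=|x|^2-dt,\qquad Q_j=x_j(|x|^2-(d+2)t),\quad 1\le j\le d.
$$
Let $\cW$ be the Wiener measure. For a path started at zero, $T_R$ is the minimum of $R^2$ and the hitting time of the sphere of radius $R$. We write $\cW_R$ for the law of $B$ stopped at $T_R$, and $\xi=B(T_R)$. Couplings of conditional laws are always chosen measurably in the condition.

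Let $q_t(y,x)$ be the transition density of $B$ killed on leaving the unit ball. By Ma{\l}ecki and Serafin \cite[Theorem 1]{MS},
\begin{equation}\label{heat}
q_t(y,x)\asymp\min\Big\{1,\frac{1-|x|}{t}\Big\}\,t^{-d/2}e^{-|x-y|^2/2t},\qquad |y|\le\tfrac12,\ |x|<1,\ t\le4.
\end{equation}
The joint density of the exit time and place is half the inner normal derivative of $q_t(y,\cdot)$.

\subsection{Two lemmas on stopped Brownian motion}
In both lemmas $C$ depends on $d$ only.

\begin{lemma}\label{l.move}
Let $f\ge1/2$ and $k$ be bounded functions of the stopped path, with $|k|\le\delta\le1/2$ and $\cW_R[k\,|\,\xi]=0$. Then $f\cW_R$ and $(f+k)\cW_R$ can be coupled so that the two paths have the same endpoint and, after a linear change of time, are at distance at most $C\delta R$.
\end{lemma}

\begin{proof}
Take $R=1$ and reparametrise all paths linearly by $[0,1]$. The duration can be recovered from the quadratic variation. For laws on $C[0,1]$ let $\dW$ be the least essential supremum of the uniform distance over all couplings. We leave the common part $(f-\frac12)\cW_1$ in place and condition on $\xi$. It is then enough to prove that, for $\mu=\cW_1(\cdot\,|\,\xi)$,
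\begin{equation}\label{flex}
\dW((1+k)\mu,\mu)\le C\|k\|_\infty\quad\text{whenever }\int k\,d\mu=0,\ |k|\le1.
\end{equation}
By Strassen's theorem \cite{Str}, $\dW(\mu,\mu')\le\delta$ if $\mu(A)\le\mu'(A^\delta)$ for all compact $A$, where $A^\delta$ is the closed $\delta$-neighbourhood. By Borell \cite{Bor}, a Gaussian measure conditioned on a convex set satisfies
$$
\mu((1-\theta)A+\theta A')\ge\mu(A)^{1-\theta}\mu(A')^\theta,\qquad 0<\theta<1.
$$
If that set has diameter at most $D$, taking it as $A'$ gives
\begin{equation}\label{grow}
\mu(A^{\theta D})\ge\mu(A)^{1-\theta}\ge\mu(A)+\theta\mu(A)(1-\mu(A)).
\end{equation}
Since $\int_Ak\,d\mu\le2\|k\|_\infty\mu(A)(1-\mu(A))$, inequality \eqref{grow} with $D=2$ implies \eqref{flex}. This settles the case $|\xi|<1$, where $\mu$ is a Brownian bridge conditioned to stay in the ball.

For $|\xi|=1$ we must also compare different durations. Let $\mu_{\tau,x}$ be the law of the bridge from $0$ to $x$, $|x|<1$, of duration $\tau\le1$, conditioned to stay in the ball. We claim that
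\begin{equation}\label{dur}
\dW(\mu_{\tau,x},\mu_{\tau',x})\le C|\log(\tau/\tau')|.
\end{equation}
It suffices to take $\tau'=\tau/(1+\delta)^2$ with $\delta$ small. Let $\gamma$ be the law of the standard bridge and
$$
P=\{b:|tx+\sqrt\tau\,b(t)|\le1\text{ for all }t\in[0,1]\}.
$$
This set is convex and contains $0$, and $2P$ has diameter at most $D=4/\sqrt\tau$. By \eqref{heat}, $\gamma(2P)\le\Lambda\gamma(P/2)$ with $\Lambda=\Lambda(d)$. Put $P'=(1+\delta)P$ and $\theta=2\delta$. For $A\subset P'$ we have $(1-\theta)A+\theta P/2\subset P\cap A^{\theta D}$, so
$$
\gamma(P\cap A^{\theta D})\ge\gamma(A)^{1-\theta}\gamma(P/2)^\theta\ge\Lambda^{-\theta}\gamma(A).
$$
In particular $\gamma(P)\ge\Lambda^{-\theta}\gamma(P')$. Hence $\nu=\gamma(\cdot|P)$ and $\nu'=\gamma(\cdot|P')$ satisfy $\nu(A^{\theta D})\ge\Lambda^{-\theta}\nu'(A)$ and $\nu'(A)\ge\Lambda^{-\theta}\nu(A)$. A further enlargement, by \eqref{grow} with parameter $\theta\log_2\Lambda$, gives
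$$
\nu(A^{C\delta D})\ge\min\{\nu'(A),\tfrac12\},\qquad \nu'(A^{C\delta D})\ge\min\{\nu(A),\tfrac12\}.
$$
If $\nu(A)>1/2$, the first inequality, applied to compact subsets of the complement of $A^{C\delta D}$, shows that still $\nu'(A^{C\delta D})\ge\nu(A)$. Thus $\dW(\nu,\nu')\le C\delta D$. Multiplying the two bridges by $\sqrt\tau$ and $\sqrt{\tau'}$, we get \eqref{dur}.

As $x\to\xi$ radially, $\mu_{\tau,x}$ converges weakly to the law $\mu_\tau$ of the path conditioned to exit at time $\tau$ at $\xi$. Indeed, the finite-dimensional densities converge. Tightness holds because, by \eqref{heat}, $\mu_{\tau,x}$ has a bounded density with respect to the bridge conditioned to stay in the tangent half-space, whose normal component is a Bessel bridge. Both \eqref{grow} and \eqref{dur} pass to the limit.

Now $\mu=\int_0^1\mu_\tau\,m(d\tau)$, where $m$ has a density comparable with $\tau^{-1-d/2}e^{-1/2\tau}$. Its distribution function $M$ therefore satisfies $\tau M'(\tau)\ge cM(\tau)$. We may assume $\|k\|_\infty\le1/8$. Put $\bar k(\tau)=\int k\,d\mu_\tau$. By \eqref{flex} for $\mu_\tau$, we can move $(1+k)\mu_\tau$ to $(1+\bar k(\tau))\mu_\tau$ at cost $C\|k\|_\infty$. The distribution function of $(1+\bar k)m$ lies between $(1\pm\|k\|_\infty)M$. So its quantile coupling with $m$ changes $\log\tau$ by at most $C\|k\|_\infty$, and \eqref{dur} completes the proof.
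\end{proof}

\begin{lemma}\label{l.smooth}
Let $R=\lambda s$ with $\lambda\ge4$. Let $Z$ depend on the path up to $T_s$, with $|Z-1|\le\eps$. If $\cW[(Z-1)Q(T_s,B(T_s))]=0$ for all caloric $Q$ of degree at most three, then $|\cW_R[Z-1\,|\,\xi]|\le C\lambda^{-4}\eps$.
\end{lemma}

\begin{proof}
Take $R=1$. Let $\psi_\xi(t,y)$ be the density of the law of $\xi$ for the motion started from $y$ at time $t$, with respect to its law for the motion started from $0$ at time $0$. By the Markov property,
$$
\cW_1[Z-1\,|\,\xi=x]=\cW[(Z-1)\psi_x(T_s,B(T_s))].
$$
On $\{|t|\le\frac12,|y|\le\frac12\}$ the function $\psi_x$ solves $\partial_t\psi+\frac12\Delta\psi=0$ and is bounded uniformly in $x$. For $|x|<1$ the bound follows from \eqref{heat}, and for $|x|=1$ from the formula for the Poisson kernel. By interior regularity, $\psi_x$ differs from its Taylor polynomial of degree three by at most $Cs^4$ for $0\le t\le s^2$, $|y|\le s$. That polynomial is caloric, so it contributes nothing.
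\end{proof}

\subsection{Patched Brownian motions}
Let $\{w(t),t\le\zeta\}$ be a random continuous path with $w(0)=0$. Its \emph{continuation} is obtained by appending an independent Brownian motion. We call $w$ an \emph{$(s,\eps)$-patch} if
\begin{itemize}
\item $\zeta$ does not exceed the time $T_s$ of the continuation;
\item the continuation has law $Z\cW$ with $|Z-1|\le\eps$;
\item $\E h(w(\zeta))=h(0)$ for all $h\in\cH$.
\end{itemize}
Then $Z$ depends only on the path up to $T_s$. By optional stopping, for caloric $Q$,
\begin{equation}\label{mom}
\E Q(\zeta,w(\zeta))-Q(0,0)=\cW[(Z-1)Q(T_s,B(T_s))].
\end{equation}
The patch is \emph{balanced} if \eqref{mom} vanishes for all caloric $Q$ of degree at most three.

Let $\lambda\ge4$ be a constant, to be fixed in Proposition \ref{p.step}. An \emph{$(s,\eps)$-patched motion} is built from a Brownian motion and an independent Poisson clock of rate
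$$
\rho=\lambda^{-6}s^{-2}.
$$
We follow the increments of the Brownian motion. Whenever the clock rings, we suspend both, insert a path whose conditional law given the past is that of an $(s,\eps)$-patch, and resume. The past may include auxiliary randomness, provided that the future increments of the motion and of the clock are independent of it. The process is \emph{balanced} if all its patches are. The empty path is a balanced patch, so rings may be ignored.

\begin{proposition}\label{p.start}
For every $\eps\in(0,1)$ there are constants $s,r_0$ and an $(s,\eps)$-patched motion which almost surely has a matching with $S$ at distance $r_0$.
\end{proposition}

\begin{proof}
We work with $S/N$, where $N$ is large, and with $s=5$. Fix a smooth radial probability density $g$ supported in $\{1\le|x|\le2\}$.

Call a law $\nu$ on $\{|x|\le3\}$ \emph{admissible} if $\int h\,d\nu=h(0)$ for $h\in\cH$. Radial laws are admissible. Suppose that $\nu$ is admissible and that its moments up to order six are close enough to those of $g$. Then $\cH\subset L^2(\nu)$ has a reproducing kernel $k_\nu$, which belongs to $\cH$ in each variable and satisfies
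\begin{equation}\label{rk}
\int k_\nu(z,x)h(x)\,\nu(dx)=h(z),\qquad h\in\cH.
\end{equation}
Admissibility means $k_\nu(0,x)=1$. Hence the average of $k_\nu(z,x)$ over any radial law of $z$ is $1$. Moreover, for some $\eta_1\in(0,1/2)$ depending only on $g$, we have $|k_\nu(z,x)-1|\le|z|/\eta_1$ when $|z|\le\eta_1$, $|x|\le3$. For such $z$, $k_\nu(z,x)\nu(dx)$ is a probability measure.

\emph{Step 1: a smooth skeleton.} Cut the walk into independent blocks, at times $0=n_0<n_1<\cdots$. A block ends when it leaves a ball centred at its starting point, whose radius is independent and distributed as $|x|$ under $g$. The law $\nu$ of its displacement $\chi$ is admissible by optional stopping. It converges weakly to $g$ as $N\to\infty$, by Donsker's theorem.

Let $\pi$ be a smooth radial density on $\{|z|\le\eta\}$, $\eta<\eta_1$. Given the block starting at $n_j$, choose $U_j$ with density $k_\nu(z,\chi)\pi(z)$. Then $U_j$ has density $\pi$, and given $U_j=z$ the displacement has law $k_\nu(z,x)\nu(dx)$. Put $Y_j=S(n_j)/N+U_j$. Given the first $j$ blocks and $U_0,\ldots,U_j$, the increment $Y_{j+1}-Y_j$ has the density
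$$
g_z(x)=\E[k_\nu(z,\chi)\pi(x+z-\chi)],\qquad z=U_j.
$$
It is admissible, by the mean value property and \eqref{rk} applied to $h(\cdot-z)$. For any $\delta>0$, taking first $\eta$ small and then $N$ large gives $|g_z(x)-g(x)|\le\delta$ for all $x$ and all $|z|\le\eta$.

\emph{Step 2: realising one increment.} Declare each ring of the clock \emph{active} with a small probability $\alpha$, independently. Let $q>0$ be the probability that an active ring occurs before the motion leaves the ball of radius $\eta_1$. Let $g'$ be the probability density proportional to $(g-\delta)_+$. If $\delta$ is small compared with $q$, then
$$
g''=\frac{g_z-(1-q)g'}{q}
$$
is an admissible probability density, uniformly within $O(\delta/q)$ of $g$.

A \emph{round} is the following procedure. Run the motion until it leaves the ball of radius $\eta_1$ or an active ring occurs. In the first case go on, ignoring all rings, until it leaves a ball with an independent radius distributed as $|x|$ under $g'$. In the second case, if the position is $y$, choose $x$ with density $k_{g''}(y,x)g''(x)$. Then insert a Brownian bridge of duration one from $y$ to $x$, conditioned to stay within distance $5$ of $y$. By rotational symmetry the endpoint has density $g'$ in the first case and $g''$ in the second. So it has density $g_z$.

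The inserted bridge has the first and, by \eqref{rk}, the third property of a patch. Its continuation has a density bounded by a constant $C_g\ge1$ depending only on $g$, because $|x-y|\le4$ and the density of $x$ is bounded. Mixed with the empty path, with weights $\alpha$ and $1-\alpha$, it is a $(5,\alpha C_g)$-patch. We choose $\alpha=\eps/C_g$, and then $\delta$, $\eta$, $N$ in this order.

Now concatenate rounds. After round $j$, which uses $z=U_j$, draw the next block and $U_{j+1}$ from their conditional law given $U_j$ and given that $Y_{j+1}-Y_j$ is the displacement of the round. This couples the walk with a patched motion that passes through the points $Y_j-Y_0$. Rounds and blocks have bounded diameters. So the proposition follows by letting $\sigma_n$, for $n_j\le n<n_{j+1}$, be the starting time of round $j$.
\end{proof}

\subsection{Change of scale}
\begin{proposition}\label{p.step}
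There are $\lambda$, $\eps_0$ and $C_0\ge1$, depending only on $d$, with the following property. Every $(s,\eps)$-patched motion $Y$ with $\eps\le\eps_0$ can be coupled with a balanced $(2\lambda s,\eps')$-patched motion $Y'$ so that
$$
\sup_{t\ge0}|Y(t)-Y'(\varphi(t))|\le C_0\eps s
$$
for a random increasing homeomorphism $\varphi$ of $[0,\infty)$. Here $\eps'=C_0\eps$ in general, and $\eps'=\eps/(4\lambda)$ if $Y$ is balanced.
\end{proposition}

\begin{proof}
The constants $C$ in this proof do not depend on $\lambda$. Put $R=\lambda s$, so that $\rho R^2=\lambda^{-4}$.

\emph{Step 1: blocks.} A ring which is not inside a block starts a block. The block consists of the patch inserted at this ring, followed by the Brownian motion until the time $T_R$ of the path seen from the start of the block. If the clock rings earlier, the block is \emph{interrupted}: it includes the second patch and ends there. Thus $Y$ alternates between blocks and independent Brownian stretches of exponential duration.

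Let $\Pi$ be the conditional law of a block given the past, and let $Z$ be the density associated with its first patch. The uninterrupted part of $\Pi$ is $f\cW_R$, where
$$
e^{-\rho R^2}Z\le f\le Z.
$$
The block ends by the time $T_{2R}$, and its endpoint has the third property of a patch by optional stopping. If the second patch were empty, the continuation of the block would have density $Z$, of which $Z-f$ comes from interrupted blocks. The second patch changes this part by a factor between $1-\eps$ and $1+\eps$. So the continuation has a density $Z'$ with
\begin{equation}\label{second}
|Z'-Z|\le\eps(Z-f)\le2\lambda^{-4}\eps.
\end{equation}

\emph{Step 2: moving the defect to the endpoint.} Let $\psi=\cW_R[Z-1\,|\,\xi]$. Then $|\psi|+2\lambda^{-4}\eps\le\delta$, where $\delta=2\eps$ in general. If $Y$ is balanced, Lemma \ref{l.smooth} and \eqref{mom} allow $\delta=C\lambda^{-4}\eps$. Define
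$$
\Pi'=\Pi+k\cW_R,\qquad k=-(Z-1)+\psi+\omega,
$$
with a correction of the form
$$
\omega=(c_0+c\cdot\xi/R)\,\phi,\qquad \phi=R^{-2}\big(T_R-\cW[T_R\,|\,|\xi|=R]\big)\mathbf 1\{|\xi|=R\}.
$$
Given $|\xi|=R$, the variables $T_R$ and $\xi$ are independent. Hence $\cW_R[k\,|\,\xi]=0$, and the endpoint has the same law under $\Pi'$ as under $\Pi$. The continuation of $\Pi'$ has the density
$$
Z'+k=1+\psi+(Z'-Z)+\omega.
$$
For $\omega=0$, \eqref{mom} and \eqref{second} show that the means of $Q_0$ and $Q_j$ under $\Pi'$ are $O(\delta R^2)$ and $O(\delta R^3)$. The correction changes them by
$$
-dR^2\,\cW[\phi^2]\,c_0\qquad\text{and}\qquad-\frac{d+2}{d}R^3\,\cW[\phi^2]\,c_j,
$$
and $\cW[\phi^2]>0$ depends on $d$ only. So we can make all these means vanish with $|\omega|\le C\delta$.

Put $\theta=(2\lambda)^{-2}$. If $\eps_0$ is small, depending on $\lambda$, then $f\ge1/2$, $|k|\le C\eps\le1/2$ and
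\begin{equation}\label{minor}
f+k\ge1-2\lambda^{-4}-C\delta\ge1-\theta.
\end{equation}
So $\Pi'$ is a probability measure, and it is the law of a balanced $(2R,C\delta)$-patch. By Lemma \ref{l.move}, we can couple $\Pi$ and $\Pi'$ with equal endpoints and at distance at most $C\eps R$, leaving interrupted blocks unchanged. Do this for each block in turn, keep the Brownian stretches, and call the result $Y'$. The errors do not accumulate, because the endpoints agree.

\emph{Step 3: slowing the clock.} By \eqref{minor},
$$
\Pi'=(1-\theta)\cW_R+\theta\Pi'',
$$
where $\Pi''$ is the law of a balanced $(2R,C\delta/\theta)$-patch. At the start of each block of $Y'$ toss a coin to choose between these two parts. The rings at which $\Pi''$ is chosen come at rate $\theta\rho=\lambda^{-6}(2R)^{-2}$. A path with law $\cW_R$ is a Brownian stretch during which a clock of this rate is ignored. The matching block of $Y$ can be drawn at the end of the block of $Y'$, as auxiliary randomness. Hence $Y'$ is a balanced $(2R,C\lambda^2\delta)$-patched motion.

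If $Y$ is balanced, then $C\lambda^2\delta=C'\lambda^{-2}\eps$. We fix $\lambda$ so large that this is at most $\eps/(4\lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{t.yes}}
Apply Proposition \ref{p.start} with $\eps=\eps_0/C_0$, and then Proposition \ref{p.step} repeatedly. We get $(s_j,\eps_j)$-patched motions $Y^{(j)}$, balanced for $j\ge1$, with $s_j\to\infty$ and
$$
\eps_{j+1}s_{j+1}=\tfrac12\eps_js_j,\qquad j\ge1.
$$
Gluing the couplings, we obtain for each $j$ a matching $\sigma^{(j)}$ of $S$ with $Y^{(j)}$ at distance
$$
r=r_0+C_0\sum_{i\ge0}\eps_is_i<\infty.
$$
Since $Y^{(j)}$ is a Brownian motion until the first ring, its law converges to $\cW$ on compact time intervals. Up to the time $\sigma^{(j)}_n$ it stays in the ball of radius $nL+r$, so these times are tight for each $n$. Take a subsequential weak limit $(S,B,\sigma)$ of $(S,Y^{(j)},\sigma^{(j)})$. Condition \eqref{match} is closed and holds in the limit. Finally, $\sigma_n\to\infty$ because $S$ is unbounded. \qed

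\subsection{Proof of Corollary \ref{c.exit}}
The corollary is immediate from \eqref{match} and the next lemma, which does not use the cubic assumption.

\begin{lemma}\label{l.time}
Let $X$ be bounded and $r,\eps>0$. In any coupling, the probability that $S$ and $B$ have a matching at distance $r$ with $|\sigma_n-n|>\eps n$ is at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
Let $N_M(w,t)$ be the largest number of non-overlapping subintervals of $[0,t]$ over each of which the first coordinate of $w$ changes by at least $M$. A matching gives
$$
N_{M+2r}(S,n)\le N_M(B,\sigma_n)\le N_{M-2r}(S,n).
$$
The greedy choice of intervals is optimal, so $N_M$ is a renewal process. Its waiting times have exponential moments. Their mean is $c_1M^2$ for $B$ and, by Donsker's theorem, $(c_1+o(1))M^2$ for $S$ as $M\to\infty$. Fix a large $M$. By Cram\'er's theorem, outside an event of probability $Ce^{-cn}$ we have $N_M(B,(1+\eps)n)>N_{M-2r}(S,n)$ and $N_M(B,(1-\eps)n)<N_{M+2r}(S,n)$.
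\end{proof}

\section{The cubic obstruction: proof of Theorem \ref{t.no}}
A matching at distance $r$ forces $|X(n)|\le2r$ for all $n$, which settles the case of unbounded $X$. So let $|X|\le L$, and let the cubic assumption fail. Projecting onto a suitable plane, we may assume that $X$ takes values in $\mathbb R^2=\mathbb C$ and that $\E X^3\ne0$. Suppose, for a contradiction, that in some coupling a matching at distance $r$ exists with positive probability.

\subsection{The paths seen from a minimum}
Attach independent uniform marks to the steps. For $v\in\mathbb R^2\setminus\{0\}$, embed $v\cdot X$ in a linear Brownian motion by Skorokhod's method \cite{Sk}, and let $-m(v)$ be the minimum of that motion up to the stopping time. We realise $m(v)$ as a function of $X$ and its mark, positively homogeneous in $v$. Then $(v\cdot X)_-\le m(v)\le L|v|$ and, by optional stopping,
\begin{equation}\label{unb}
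\E[t+v\cdot X;\ m(v)\ge t]=0,\qquad t>0.
\end{equation}
The \emph{$v$-level} of the $k$-th step of a marked path $W$ is $v\cdot W(k-1)-m_k(v)$. By \eqref{unb}, using levels in place of positions removes the mean overshoot.

Let $\{S^v(k),k\in\mathbb Z\}$ be the marked walk seen from its first minimum in the direction $v$. Its halves are independent Doob transforms: $S$ conditioned to stay in $\{v\cdot z\ge0\}$, and $-S$ conditioned to stay in $\{v\cdot z>0\}$; see \cite{Ber,BD}. Let $\{B^v(t),t\in\mathbb R\}$ be the Brownian analogue. In each half of $B^v$ the component along $v$ is a three-dimensional Bessel process, and the other component is an independent Brownian motion. We need the following standard facts.

\begin{lemma}\label{l.local}
Let $W$ be $S$ or $S^{v'}$, and let $J$ be a compact time interval not containing $0$. Let $k_\eta$ be the first minimiser of $v\cdot W$ on $\eta^{-2}J$. As $\eta\to0$:
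\begin{itemize}
\item[(a)] $W(k_\eta+\cdot)-W(k_\eta)$ converges to $S^v$, in total variation on finite sets of indices. It is asymptotically independent of the rescaled path $\eta W([\cdot/\eta^2])$, which converges to $B$ or $B^{v'}$.
\item[(b)] For each $h$, the largest distance from $k_\eta$ to an index $k\in\eta^{-2}J$ with $v\cdot W(k)\le v\cdot W(k_\eta)+h$ is tight.
\end{itemize}
The same holds for $B$ and $B^{v'}$, with the limit $B^v$.
\end{lemma}

\begin{proof}
Let $W=S$. Given $k_\eta$, the two sides are independent walks conditioned to stay in a half-plane for times of order $\eta^{-2}$. Their first steps converge in total variation to those of the Doob transforms \cite{BD}. The rest of each side converges after scaling to the half-plane meander, whatever these steps are \cite[Theorem 1]{DuW}. This gives (a). The probability of staying in the half-plane for $k$ steps has order $k^{-1/2}$, and that of also ending below height $h$ is $O(k^{-3/2})$. So a side of length $N$ visits heights below $h$ after time $j$ with probability at most
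$$
C\sum_{j<k\le N}k^{-3/2}\Big(\frac{N}{N-k+1}\Big)^{1/2}\le Cj^{-1/2},
$$
which gives (b).

The rescaled $S^{v'}$ converges to $B^{v'}$ by \cite[Theorem 2]{DuW}. Restrict to paths whose rescaled version stays, on $J$, in a compact subset of the open half-plane. There the density of $S^{v'}$ with respect to the free walk is a ratio of two values of the harmonic function. It is bounded and converges to a continuous functional of the rescaled path, so (a) and (b) carry over. The Brownian case is the same.
\end{proof}

A \emph{$v$-pair} is a coupling of $B^v$ with a randomly translated copy of $S^v$, together with a two-sided matching at distance $r$. Its \emph{gap} $G$ is $\min v\cdot B^v$ minus the lowest $v$-level of the translated walk. Clearly $|G|\le(r+L)|v|$.

There is a $v$-pair for every $v$. Indeed, condition our coupling on the existence of a matching, and centre $S$ and $B$ at the minima of $v\cdot S$ and $v\cdot B$ on $[\eta^{-2},2\eta^{-2}]$. Increments over this interval are asymptotically independent of any fixed event, so the marginals converge to $S^v$ and $B^v$. By Lemmas \ref{l.time} and \ref{l.local}(b) the centred matchings are tight. Any subsequential limit is a $v$-pair. Hence
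$$
b(v)=\sup\{\E G:\ v\text{-pairs}\}
$$
is well defined and positively homogeneous, and $|b(v)|\le(r+L)|v|$.

\subsection{A test functional}
Fix a unit vector $v$ and rotate the coordinates $z=x+iy$ so that $v=(0,1)$. Let $\eps>0$ be small and $v_\pm=(\pm\eps,1)$. Let $a_1$ be the $2\pi$-periodic function equal to $(\frac14-|x|)_+$ on $[-\pi,\pi]$, and put
$$
a_2(x)=a_1(x-1),\qquad f_i(z)=y-\eps a_i(x),\qquad D_i=\{f_i>0\}.
$$
The supports of $a_1$ and $a_2$ are disjoint, so $\max\{f_1,f_2\}=y$. For a continuous path $w$ define
$$
F(w)=\inf_{s\le t}\max\{f_1(w(s)),f_2(w(t))\},\qquad \Gamma(w)=\inf_t y(w(t))-F(w).
$$
For a marked path $W$ with steps $\eta X$ we use the same definitions, with $f_i$ replaced by the levels
$$
f_{i,k}=f_i(W(k-1))-\eta\,m_k\big(\nabla f_i(W(k-1))\big),
$$
and similarly for $y$. At kinks we take right derivatives. The functional $\Gamma$ is bounded and invariant under vertical shifts. It depends only on the part of the path within bounded height of the minimum.

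Let $\Phi$ be an independent horizontal shift, uniform on $[0,2\pi]$. We shall evaluate
$$
A(\eps)=\lim_{\eta\to0}\eta^{-1}\big(\E\Gamma(\Phi+\eta S^v)-\E\Gamma(\Phi+B^v)\big)
$$
directly, and bound it by means of $v$-pairs.

\begin{proposition}\label{p.exp}
For small $\eps$ the limit $A(\eps)$ exists. Moreover, uniformly in $v$,
$$
A(\eps)=\eps^2\big(c_*\operatorname{Re}\E X^3+o(1)\big),\qquad\eps\to0,
$$
where $c_*>0$ is an absolute constant and $X$ is written in the rotated coordinates.
\end{proposition}

\begin{proposition}\label{p.zoom}
For small $\eps$ there is a number $q$ with $0\le q\le C\eps$ such that
$$
A(\eps)\le q\,\big(b(v_+)+b(v_-)-2b(v)\big).
$$
\end{proposition}

These propositions prove Theorem \ref{t.no}. Indeed, $\operatorname{Re}\E X^3\ge|\E X^3|/2$ for all $v$ in some arc of the unit circle. On this arc $b(v_+)+b(v_-)-2b(v)\ge c\eps$ for all small $\eps$. Put $\tilde b(\theta)=b(e^{i\theta})$ and $\alpha=\arctan\eps$. Since $|v_\pm|=1+O(\eps^2)$ and $\tilde b$ is bounded,
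$$
\tilde b(\theta+\alpha)+\tilde b(\theta-\alpha)-2\tilde b(\theta)\ge c\eps/2
$$
on the arc. Summing around its midpoint $\theta_0$ gives
$$
\tilde b(\theta_0+j\alpha)+\tilde b(\theta_0-j\alpha)-2\tilde b(\theta_0)\ge cj^2\eps/2
$$
for $j$ up to a constant multiple of $1/\eps$. As $\eps\to0$ this contradicts the boundedness of $\tilde b$.

\subsection{Proof of Proposition \ref{p.exp}}
We identify $x$ modulo $2\pi$. A path is in state 1 until $f_1\le0$. From that moment it is in state 2 until $f_2\le0$, and then it is in state 3. For the walk we use the levels $f_{i,k}$, and both changes may occur in one step. Thus $F\le0$ if and only if state 3 is reached.

Put $H_3=0$. For $i=2,1$ let $H_i$ be the continuous function which is harmonic in $D_i$, equals $H_{i+1}$ outside $D_i$, and has $H_i-y$ bounded in $D_i$. Above the graphs, the horizontal mean of $H_1$ is $y-\beta$ for a constant $\beta$. Let $\Sigma_2$ be the set of corners of $\partial D_2$. Let $\Sigma_1$ consist of the corners of $\partial D_1$ and the points of $\Sigma_2$ at height zero. In state $i$ we write $\varrho=\min\{1,{\rm dist}(z,\Sigma_i)\}$.

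\emph{Step 1: bounds near the corners.} Start the walk with steps $\eta X$ at height at least $1/2$. There is a $\gamma_0\in(0,1/2)$, independent of $\eps$, such that for $\delta\ge\eta$,
\begin{equation}\label{occ}
\pr(\varrho\le\delta\text{ at some step before state 3})\le C\delta^{\gamma_0},\qquad
\E\#\{\text{such steps}\}\le C\delta^{\gamma_0+2}\eta^{-2}.
\end{equation}
Indeed, at each dyadic distance from a corner the walk has a chance, bounded from below, of passing under the graph before the distance is halved. Near a corner at height zero, passing below the axis leads to state 3. Near the top corner of $\partial D_i$, passing under the graph ends state $i$, which began at a positive distance from that corner. This gives the first bound. The second follows because, from distance $\delta$, the state ends within $\delta^2\eta^{-2}$ steps with probability bounded from below. For the same reason the number of steps below height $j\ge1$ before state 3 has $L^2$-norm $O(j^2\eta^{-2})$.

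Fix $\gamma\in(1-\gamma_0,1)$. Write $H_2=y-\eps V_2$ in $D_2$ and $H_1=y-\eps^2V_1$ in $D_1$. The boundary values of $V_2$ are $a_2(x)$. Those of $V_1$ are $\eps^{-1}V_2(x,\eps a_1(x))$ on the support of $a_1$, and zero elsewhere. Near that support $V_2$ extends by odd reflection. So both boundary functions are Lipschitz, and smooth on each side of the boundary, uniformly in $\eps$. All angles of $D_i$ are at most $\pi+2\eps$. For small $\eps$ the barrier $\varrho^\gamma\cos(\gamma\vartheta)$, with $\vartheta$ measured from the vertical, shows that $V_i$ differs from its value at a corner by $O(\varrho^\gamma)$. Local estimates up to a flat boundary, and Fourier series for large $y$, now give
\begin{equation}\label{reg}
|\nabla^jV_i|\le C\varrho^{\gamma-j}e^{-y}\quad\text{in }D_i,\qquad1\le j\le4,
\end{equation}
uniformly in small $\eps$.

\emph{Step 2: the drift.} In Steps 2 and 3, $\eps$ is fixed and the constants may depend on it. Let $M_k=H_i(W(k))$, where $i$ is the state after step $k$, and let $d_k$ be the conditional mean of $M_k-M_{k-1}$. Put
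$$
\cT=\tfrac16\E(X\cdot\nabla)^3.
$$
Let $z=W(k-1)$ be in state $i\le2$, and let $C_1$ be a large constant. If $\varrho<C_1\eta$, then $|d_k|\le C\eta^\gamma$. If $\varrho\ge C_1\eta$, then $z\in D_i$ and
\begin{equation}\label{drift}
d_k=\eta^3\cT H_i(z)+O(\eta^4\varrho^{\gamma-4}e^{-y})+O(\eta^2\varrho^{\gamma-2})\,\pr(\text{the state changes}\,|\,\text{past}).
\end{equation}
Far from $\partial D_i$ this is Taylor's formula, since $H_i$ is harmonic. The state can change only within $O(\eta)$ of a side of $\partial D_i$. The new state $i'$ is then determined: it is 2 on the slanted sides of $\partial D_1$, and 3 otherwise. The function $H_{i'}$ is harmonic near the side, and $H_i-H_{i'}$ vanishes on it. So $H_i$ has a harmonic extension across the side, by reflection. Taylor's formula for this extension gives the first two terms of \eqref{drift}. On the event $\{\eta\,m_k(\nabla f_i(z))\ge f_i(z)\}$ we must add the difference between $H_{i'}$ and the extension. At $z+\eta X$ this difference is
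$$
c(z)\big(f_i(z)+\eta\nabla f_i(z)\cdot X\big)+O(\eta^2\varrho^{\gamma-2}),
$$
with $c(z)$ not depending on the step. The main term has mean zero on that event, by \eqref{unb}. This proves \eqref{drift}.

Sum over dyadic values of $\varrho$, using \eqref{occ} and the fact that the state changes at most twice. All error terms together have expectation $O(\eta^{\gamma+\gamma_0})=o(\eta)$. The main terms with $\varrho\le\delta$ contribute $O(\eta\delta^{\gamma+\gamma_0-1})$, and those with $y\ge j$ contribute $O(\eta j^2e^{-j})$. In particular $\E\sum_k|d_k|=O(\eta)$, uniformly in the starting point and state.

Now start in state 1 at $(\Phi,h)$, $h\ge1$. Until the walk first comes down to height $1$, the $d_k$ have mean zero, because $\Phi$ is uniform and the horizontal mean of $H_1$ is affine. From then on Donsker's theorem applies to the remaining main terms. Uniformly in $h\ge1$ we get
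\begin{equation}\label{total}
R_\eta(h):=\E\sum_kd_k=\eta I+o(\eta),\qquad I=\E\int_0^\infty\cT H_{i(t)}(B(t))\,dt.
\end{equation}
Here $B$ starts at $(\Phi,1)$, and $i(t)$ is its state.

\emph{Step 3: $A(\eps)=-I$.} Stop the walk when it exceeds a height $M>h$. At that time $H_i=M+O(1)$ for $i\le2$, and the probability of not being in state 3 is $O(h/M)$. Optional stopping gives
$$
\pr(F>0)=\frac{h-\beta+R_\eta(h)}{M}+O\Big(\frac h{M^2}\Big).
$$
Let $\underline y$ be the lowest $v$-level of the stopped walk. By \eqref{unb}, the same argument gives $\pr(\underline y>0)=h/M+O(h/M^2)$.

Shift the path so that it starts at height zero, and stop it at height $\Lambda N$. For $h\in[N,2N]$ we obtain
$$
\pr(\underline y>-h)-\pr(F>-h)=\frac{\beta-R_\eta(h)}{\Lambda N}+O\Big(\frac1{\Lambda^2N}\Big).
$$
Integrate over $h\in[N,2N]$ and let $N\to\infty$. Since $\Gamma=\underline y-F$ is bounded, the integral of the left side is $\E[\Gamma;\,-\underline y\in[N,2N]]+o(1)$. By Lemma \ref{l.local} it converges to
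$$
\Big(\frac2{\Lambda+2}-\frac1{\Lambda+1}\Big)\E\Gamma(\Phi+\eta S^v).
$$
Multiply by $\Lambda$, let $\Lambda\to\infty$ and use \eqref{total}. This gives $\E\Gamma(\Phi+\eta S^v)=\beta-\eta I+o(\eta)$. For Brownian motion $H_{i(t)}(B(t))$ is a martingale, so $\E\Gamma(\Phi+B^v)=\beta$. Hence $A(\eps)=-I$.

\emph{Step 4: small $\eps$.} Let $g_i$ be the occupation density of $B$ in state $i$, with respect to $dz=dx\,dy/2\pi$. Then
$$
\eps^{-2}A(\eps)=\int_{D_1}g_1\,\cT V_1\,dz+\int_{D_2}\eps^{-1}g_2\,\cT V_2\,dz.
$$
Write $Pa$ for the bounded harmonic extension of a periodic function $a$ to $\{y>0\}$. The motion killed at $y=0$ has occupation density $g_0=2\min\{y,1\}$. The difference $g_0-g_1$ is bounded and harmonic in $D_1$, with boundary values $2\eps a_1$. Hence $g_2\le g_0-g_1\le\eps$ and $\eps^{-1}(g_0-g_1)\to2Pa_1$. The remainder $g_0-g_1-g_2$ comes from paths that reach state 3 at a positive height. This event has probability $O(\eps)$ and the height is at most $\eps$, so the remainder is $O(\eps^2)$ at each fixed point. Therefore
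$$
g_1\to g_0,\qquad\eps^{-1}g_2\to2Pa_1,\qquad V_2\to Pa_2,\qquad V_1\to P\big(a_1\,\partial_yPa_2(\cdot,0)\big).
$$
By the barrier of Step 1, $g_1$ and $\eps^{-1}g_2$ are $O(\varrho^\gamma)$. With \eqref{reg}, both integrands are $O(\varrho^{2\gamma-3}e^{-y})$. This is integrable since $\gamma>1/2$, so we may pass to the limit.

The first integral tends to zero, because third derivatives of a bounded periodic harmonic function have zero horizontal mean. For the second, note that $\cT$ multiplies $e^{ikx-|k|y}$ by
$$
\tfrac16\E(ik\operatorname{Re}X-|k|\operatorname{Im}X)^3=\tfrac16\big(|k|^3\operatorname{Im}\E X^3-ik^3\operatorname{Re}\E X^3\big).
$$
Let $\hat a_k$ be the Fourier coefficients of $a_1$. They are real, and those of $a_2$ are $\hat a_ke^{-ik}$. Thus
$$
2\int Pa_1\,\cT Pa_2\,dz=\frac13\sum_{k\ge1}k^2\hat a_k^2\big(\cos k\,\operatorname{Im}\E X^3-\sin k\,\operatorname{Re}\E X^3\big).
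$$
The cosine sum is a multiple of $\int a_1'a_2'\,dx=0$. As a distribution on $(0,2\pi)$,
$$
-\sum_{k\ge1}k^2\sin kt=\frac{\cos(t/2)}{4\sin^3(t/2)}.
$$
The number $-\sum k^2\hat a_k^2\sin k$ is the average of $a_1(x)a_2(x')$ times this kernel at $t=x'-x$. Here $t\in[\frac12,\frac32]$, so it is positive. This defines $c_*$. The convergence is uniform in $v$, because $I$ is a linear form in the third moments of $X$ whose coefficients depend only on $\eps$. \qed

\subsection{Proof of Proposition \ref{p.zoom}}
\emph{Step 1: the point which determines $F$.} Let $w=\Phi+B^v$. Almost surely, local minima of $f_1(w)$ and $f_2(w)$ attained at different times have different values, since the vertical displacement between disjoint time intervals has a density. Almost surely, none of them lies over a kink of $a_1$ or $a_2$. Indeed, each is a two-sided cone point of angle at most $\pi+2\eps$. By Evans \cite{Ev}, cone points of angle $\alpha\ge\pi$ form a set of Hausdorff dimension $2-2\pi/\alpha$, which here is less than one. Its horizontal projection is a null set, and $\Phi$ is uniform.

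Let $s\le t$ attain $F(w)$. If $s=t$, then $y(w(s))=F(w)\le0$, so $s=0$. Near that time one of $f_1(w),f_2(w)$ equals $y(w)$ and has a local minimum with value $F(w)$. If $s<j<t$, then
\begin{equation}\label{split}
F(w)=\max\Big\{\min_{(-\infty,j]}f_1(w),\ \min_{[j,\infty)}f_2(w)\Big\},
\end{equation}
so $s$ or $t$ is a local minimum with value $F(w)$. In both cases there is a unique time $t_*$ at which some $f_i(w)$ has a local minimum equal to $F(w)$. Let $v_*=\nabla f_i(w(t_*))\in\{v,v_+,v_-\}$. If $v_*=v$, then $f_i=y$ there and $t_*=0$. Otherwise $t_*\ne0$, because $v_\pm\cdot B^v$ has no local minimum at time zero.

This description is stable. Let $W_\eta$ be any marked paths with steps of size $O(\eta)$, matched with $w$ at distance $O(\eta)$. Their levels are within $O(\eta)$ of the matched values of $f_i(w)$. So the times matched with their optimal pairs accumulate at optimal pairs $(s,t)$ of $w$. If $s<t$, we apply \eqref{split} to $W_\eta$. If $s=t=0$, then near that time one of $f_{1,k},f_{2,k}$ is the $v$-level and the other does not exceed it. In either case, for small $\eta$, $F(W_\eta)$ is the least of the levels $f_{i,k}$ over the steps matched with a small neighbourhood of $t_*$.

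The same argument shows that the periodic Lipschitz function $x\mapsto F(x+B^v)$ has, at $x=\Phi$, derivative equal to the first coordinate of $v_*$. This derivative has mean zero, so
$$
\pr(v_*=v_+)=\pr(v_*=v_-)=:q.
$$
If $v_*\ne v$, then $F(w)<0$, and the path is below height $\eps$ over the supports of both $a_1$ and $a_2$. One half of $B^v$ is then below height $\eps$ after the first time $T$ at which its horizontal displacement reaches $1/4$. A three-dimensional Bessel process at height $y>\eps$ reaches $\eps$ with probability $\eps/y$. Hence $q\le C\eps\,\E T^{-1/2}\le C\eps$.

\emph{Step 2: a new pair.} Take a $v$-pair with gap $G$. Scale space by $\eta$ and time by $\eta^2$, and shift both paths by an independent $\Phi$. We get paths $W_\eta$ and $w_\eta$, where $w_\eta$ has the law of $w$. The random translation of $S^v$ does not change $\E\Gamma(W_\eta)$, because $\Phi$ is uniform.

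Since $f_i$ is affine near $w_\eta(t_*)$, Step 1 shows that $F(w_\eta)-F(W_\eta)=\eta G_*$ with probability tending to one. Here $G_*$ is the gap, in the original units, between the local minimum of $v_*\cdot B^v$ at the time $\eta^{-2}t_*$ and the lowest $v_*$-level of the nearby steps. If $v_*=v$, then $G_*=G$. Also $|\Gamma(W_\eta)-\Gamma(w_\eta)|\le C\eta$ always. Therefore
\begin{equation}\label{gapdiff}
A(\eps)=\lim_{\eta\to0}\sum_\pm\E[G_*-G;\ v_*=v_\pm].
\end{equation}
The rescaled path $w_\eta$ is asymptotically independent of $B^v$ on any bounded time interval, and hence of the fixed variable $G$. So $\E[G;\,v_*=v_\pm]\to q\,\E G$.

In any subsequential limit, $W_\eta$ and $w_\eta$ become two copies of $w$ tracing the same curve. The parametrisation of a Brownian path is determined by its curve, through the counts $N_M$ of Lemma \ref{l.time} as $M\to0$. So the two limits coincide. On $\{v_*=v_\pm\}$, the time $t_*$ minimises $v_\pm\cdot w_\eta$ in the interior of some rational interval $J$ not containing $0$. Split the event according to the first such $J$ in a fixed enumeration, and apply Lemma \ref{l.local} to each path.

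By part (a), conditionally on $\{v_*=v_\pm\}$, the two paths centred at these minima converge in the original units to $S^{v_\pm}$ and $B^{v_\pm}$. By part (b), the centred matchings are tight and $G_*$ is determined by a tight number of steps. So every subsequential limit is a $v_\pm$-pair whose gap is the limit of $G_*$. Consequently
$$
\limsup_{\eta\to0}\E[G_*;\,v_*=v_\pm]\le q\,b(v_\pm).
$$
Now \eqref{gapdiff} gives $A(\eps)\le q\,(b(v_+)+b(v_-)-2\E G)$. Letting $\E G$ approach $b(v)$ proves the proposition, and with it Theorem \ref{t.no}. \qed

\end{document}
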